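\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\eps{\varepsilon}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\def\d{\,{\rm d}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Stable solutions in dimension ten]{Isolated singularities of stable solutions in dimension ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that stable solutions of $-\Delta u=f(u)$ in dimension ten have only isolated singularities, for every nonnegative, nondecreasing and convex $C^1$ function $f$. We also show that entire stable solutions of subpolynomial growth are radial in this dimension, and we obtain a quantitative Gidas--Ni--Nirenberg theorem with constants independent of $f$.
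\end{abstract}

\maketitle

\section{Introduction}

A solution of the semilinear equation
\begin{equation}\label{eq:pde}
-\Delta u=f(u)\quad\text{in an open set }\Omega\subset\R^d
\end{equation}
is called stable if
\begin{equation}\label{eq:stable}
Q[\xi]:=\int_\Omega|\nabla\xi|^2-\int_\Omega f'(u)\xi^2\ge0,\quad\forall\xi\in C_c^\infty(\Omega).
\end{equation}
The basic singular example is $u=-2\log|x|$, with $f(u)=2(d-2)e^u$. Comparison with Hardy's inequality
\begin{equation}\label{eq:Hardy}
h[\xi]:=\int_{\R^d}|\nabla\xi|^2-\frac{(d-2)^2}{4}\int_{\R^d}\frac{\xi^2}{|x|^2}\ge0
\end{equation}
shows that, for $d\ge3$, it is stable exactly when $d\ge10$. For $d=10$ we have $Q=h$. This article concerns the singularities of arbitrary stable solutions in this borderline dimension.

Let $\cF$ be the set of nonnegative, nondecreasing, convex functions $f\in C^1(\R)$. A \emph{stable weak solution} is a function $u\in H^1_{\rm loc}(\Omega)$ with $f(u)\in L^1_{\rm loc}(\Omega)$ which satisfies \eqref{eq:stable} and solves \eqref{eq:pde} in the sense of distributions. Its \emph{singular set} $\Sigma(u)$ consists of the points of $\Omega$ near which $u$ is not essentially bounded. Outside $\Sigma(u)$ the solution is $C^2$.

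The problem of describing $\Sigma(u)$ was raised, for extremal solutions, by Brezis and V\'azquez \cite{BV,B}. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that $\Sigma(u)$ is empty for $d\le9$. For $d=10$, Peng, Zhang and Zhou \cite{PZZ} showed that $u$ is locally in BMO. For the scale invariant nonlinearity $f(u)=e^u$, Wang \cite{W} bounded the Hausdorff dimension of $\Sigma(u)$ by $d-10$. For general convex $f$, Figalli and Franceschini \cite{FF} proved an $\eps$-regularity theorem and the dimension bound $d-2q_f$, where $q_f\ge1$ depends on the behavior of $f$ at infinity. To our knowledge, it has remained open whether for $d=10$ and general $f$ the singular set is discrete, or even zero-dimensional. Our main result answers this question. Below, $|a\wedge b|^2=|a|^2|b|^2-(a\cdot b)^2$.

\begin{theorem}[Isolated singularities]\label{thm:1}
Let $d=10$, let $f\in\cF$, and let $u$ be a stable weak solution in $\Omega$. Then $\Sigma(u)$ has no accumulation point in $\Omega$. Moreover, if $y\in\Sigma(u)$, then as $x\to y$ we have $u(x)\to+\infty$ and
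\begin{equation}\label{eq:asym}
|\nabla u(x)|=O(|x-y|^{-1}),\qquad |(x-y)\wedge\nabla u(x)|\le o(1)\,|x-y|\,|\nabla u(x)|.
\end{equation}
\end{theorem}

\begin{remark}
The example $-2\log|x|$ shows that singularities occur and that the first bound in \eqref{eq:asym} is sharp. Adding a variable to it gives a stable solution in $\R^{11}$ which is singular along a line. For radial solutions, bounds of this type are due to Cabr\'e--Capella \cite{CC} and Villegas \cite{V}.
\end{remark}

\begin{remark}
Let $\Omega\subset\R^{10}$ be smooth and bounded, and let $f\in\cF$ be superlinear with $f(0)>0$. The extremal solution of the Dirichlet problem for $-\Delta u=\lambda f(u)$ is a stable weak solution, and it is bounded near $\partial\Omega$ if $\Omega$ is convex; see \cite{CFRS}. Hence on a convex domain it blows up at finitely many points at most.
\end{remark}

The same argument applies at infinity. Entire stable solutions in $\R^{10}$ are constant if they are bounded from below, by Dupaigne and Farina \cite{DF}, or if they grow more slowly than $\log|x|$, by \cite{PZZ}. At logarithmic growth there are nonconstant ones, such as the radial solutions for $f(u)=e^u$ \cite{JL}. The next result shows that all examples of this growth are radial.

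\begin{theorem}[Entire solutions]\label{thm:2}
Let $f\in\cF$ and let $u\in C^2(\R^{10})$ be a stable solution. Assume that for every $\eps>0$ there is $C_\eps$ with $u(x)\ge-C_\eps(1+|x|)^\eps$ for all $x$. Then $u$ is radially symmetric about some point.
\end{theorem}

Some growth assumption is needed, as $u=-x_1^2$ shows. The statement fails in $\R^{11}$, again by adding a variable.

Theorems \ref{thm:1} and \ref{thm:2} require a way to carry approximate radial symmetry from one scale to all smaller scales. We say that a domain $E$ is \emph{$\kappa$-round} about a point $z$ if
$$
E=\{z+r\omega:\ \omega\in\Sp,\ 0\le r<\rho(\omega)\},\qquad\|\nabla\log\rho\|_\infty\le\kappa,
$$
for a positive function $\rho\in C^1(\Sp)$, where $\Sp$ is the unit sphere. The following result holds in every dimension $d\ge3$ and needs neither stability nor convexity.

\begin{theorem}[Nearly round domains]\label{thm:3}
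Let $d\ge3$. There are $\kappa_0,C>0$, depending only on $d$, with the following property. Let $E$ be $\kappa$-round about some point, with $0<\kappa\le\kappa_0$. Let $f\in C^1(\R)$ be nonnegative and nondecreasing, and let $u\in C^2(E)\cap C(\overline E)$ solve \eqref{eq:pde} in $E$, with $u>0$ in $E$ and $u=0$ on $\partial E$. Then $u$ has exactly one critical point $x_0$, and all the sets $\{u>s\}$, $0<s<\max u$, are $C\kappa$-round about $x_0$. In particular, for $x\in E$,
\begin{gather}
|(x-x_0)\wedge\nabla u(x)|\le C\kappa\,|x-x_0|\,|\nabla u(x)|,\label{eq:angle}\\
u(x)\le u(x')\quad\text{whenever }|x'-x_0|\le\tfrac12|x-x_0|.\label{eq:mono}
\end{gather}
\end{theorem}

\begin{remark}
For $\kappa=0$ this is the symmetry theorem of \cite{GNN}. Quantitative versions were given in \cite{R,CCPP}, with constants depending on $f$ and on bounds for $u$. Here it is essential that the constants are universal and that the estimate holds up to the maximum point.
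\end{remark}

\begin{remark}
Our strategy is taken from the proof of the Hardy--Sobolev interpolation inequalities of Dietze and Nam \cite{DN}. They distinguish two cases according to the size of the deficit in \eqref{eq:Hardy} about the best center. A large deficit is handled by an estimate involving Morrey norms. A small deficit is reduced to radial functions, for which the substitution $\xi=|x|^{-(d-2)/2}\phi(\log|x|)$ leaves a problem on the line.

We apply this alternative to $Q$ in place of $h$, at each center and each scale, with the test function $x\cdot\nabla u$ of \cite{CC,CFRS}. Either a Morrey quantity decays, or the deficit is small and $u$ is nearly radial. The rearrangement used in \cite{DN} would destroy the equation. We replace it by the observation that a small deficit forces $u$ to nearly solve a \emph{wave equation} on $\R\times\Sp$, in which $f$ does not appear. The inequalities of \cite{DN} are not used themselves.
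\end{remark}

\begin{remark}
Two {\bf open questions} are not addressed here. Is $\dim\Sigma(u)\le d-10$ for all $f\in\cF$ when $d\ge11$? Can an extremal solution on a convex domain in $\R^{10}$ have more than one singular point? By \eqref{eq:mono}, applied to the minimal solutions, the answer to the second question is no for $\kappa_0$-round domains.
\end{remark}

Section \ref{sec:radial} contains the proof of Theorem \ref{thm:3}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:general}.

\section{Nearly radial case}\label{sec:radial}

This section is devoted to Theorem \ref{thm:3}. Constants depend only on $d$ unless indicated otherwise. We place the origin at a maximum point of $u$ and write $\cR=x\wedge\nabla$. This operator commutes with $\Delta$ and annihilates radial functions.

For $0\le s<\max u$ let $E_s=\{u>s\}$, and let $B^s=B_{r(s)}$ be the centered ball of the same volume. We call a level $s$ \emph{good} if $E_s$ is $\frac1{10}$-round about the origin and $\nabla u\neq0$ on $\partial E_s$. For a good level, let $\rho_s$ be the radial function of $E_s$ and put $\psi_s=\omega\wedge\nabla\log\rho_s$. Then $|\psi_s|=|\nabla\log\rho_s|$, and differentiating $u(\rho_s(\omega)\omega)=s$ gives
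\begin{equation}\label{eq:psi}
\cR u=-(x\cdot\nabla u)\,\psi_s\quad\text{on }\partial E_s.
\end{equation}
We have to show that all levels $s>0$ are good and that $\|\psi_s\|_\infty\le C\kappa$. The bounds \eqref{eq:angle} and \eqref{eq:mono} then follow from \eqref{eq:psi} and from $\max\rho_s\le e^{\pi C\kappa}\min\rho_s$.

\step{Step 1: Moving planes.} We use the method of moving planes in the following form \cite{GNN,BN}. Let $e$ be a unit vector. If for every $\lambda>\lambda_0$ the reflection in $\{x\cdot e=\lambda\}$ maps $\overline{E_s}\cap\{x\cdot e>\lambda\}$ into $E_s$, then $e\cdot\nabla u<0$ in $E_s\cap\{x\cdot e>\lambda_0\}$. As in \cite{CG}, this controls the normals of the inner level sets.

\begin{lemma}\label{lem:planes}
Assume that $E_s$ is $\delta$-round about some point, with $\delta>0$ sufficiently small, and put $\sigma=\delta r(s)$. Then
\begin{equation}\label{eq:planes}
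x\cdot\nabla u<0\quad\text{and}\quad|\cR u|\le C\sigma|\nabla u|\qquad\text{in }E_s\setminus B_{C\sigma}.
\end{equation}
For every $s'>s$, either $E_{s'}\subset B_{C\sigma}$, or $s'$ is good and $\|\nabla\rho_{s'}\|_\infty\le C\sigma$.
\end{lemma}

\begin{proof}
Let $z$ be the center and $\rho$ the radial function, and for the moment use coordinates centered at $z$. Let $x\in\overline{E_s}$ with $x\cdot e>\lambda>0$, and let $x'$ be its reflection. Then $|x|^2-|x'|^2=2\lambda|x-x'|$. If $|x'|<\min\rho$, then $x'\in E_s$. Otherwise
$$
|x|-|x'|\ge\frac{\lambda|x-x'|}{\max\rho},\qquad\Big|\rho\Big(\frac{x}{|x|}\Big)-\rho\Big(\frac{x'}{|x'|}\Big)\Big|\le C\delta|x-x'|,
$$
and again $x'\in E_s$ if $\lambda>C\sigma$.

Returning to the original coordinates, we have shown that $e\cdot\nabla u(x)<0$ whenever $x\in E_s$ and $(x-z)\cdot e>C\sigma$. The origin is a critical point, so $|z|\le C\sigma$. Thus $e\cdot\nabla u(x)<0$ whenever $x\cdot e>2C\sigma$. The choices $e=x/|x|$ and $e\perp\nabla u(x)$ give \eqref{eq:planes}.

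Since $|z|\le C\sigma$, the set $E_s$ is star-shaped about the origin. By \eqref{eq:planes}, outside a ball $B_{C\sigma}$ each level set is locally a radial graph with $|\nabla\rho|\le C\sigma$, and it meets each ray at most once. Suppose that $\partial E_{s'}$ has a point outside $B_{C'\sigma}$, with $C'$ large. Along a great circle the radius changes by at most $\pi C\sigma$, so this graph extends over all of $\Sp$. We have $u<s'$ outside the graph by \eqref{eq:planes}, and $u>s'$ inside by the minimum principle. This proves the last statement.
\end{proof}

In the situation of Lemma \ref{lem:planes} we obtain, for $s'>s$ and $j=1,2$,
\begin{gather}
s'\text{ is good and }\|\psi_{s'}\|_\infty\le C\sigma/r(s')\quad\text{if }r(s')\ge C\sigma,\label{eq:inward}\\
E_{s'}\triangle B^{s'}\subset\big\{\big||y|-r(s')\big|\le C\sigma\big\},\qquad
\int_{E_{s'}\triangle B^{s'}}|y|^j\d y\le Cr(s')^d\,\sigma\,(r(s')+\sigma)^{j-1}.\label{eq:moments}
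\end{gather}
We may replace $u$ by $u-s_0$ and $E$ by $E_{s_0}$, with $s_0>0$ arbitrarily small. So we assume from now on that the level $0$ is good and that $\|\psi_0\|_\infty\le C\kappa$.

\step{Step 2: Removing the first harmonic.} Let $P$ be the orthogonal projection in $L^2(\Sp)$ onto the spherical harmonics of degree at least two, acting componentwise. Since $1-P$ has finite rank, $P$ is bounded on $L^\infty$. We claim that there is $c_1>0$ such that
\begin{equation}\label{eq:first}
\|\psi_s\|_\infty\le C\|P\psi_s\|_\infty\quad\text{if $s$ is good and }\|\psi_s\|_\infty\le c_1.
\end{equation}
Write $\log\rho_s=\log\bar r+\beta\cdot\omega+P\log\rho_s$. Then $\psi_s=\omega\wedge\beta+P\psi_s$ and $|\beta|\le C\|\psi_s\|_\infty$. The vector $n=\omega-\nabla\log\rho_s$ is normal to $\partial E_s$ at $x=\rho_s\omega$. With $z=\bar r\beta$ we have
$$
(x-z)\wedge n=-\bar r\,P\psi_s+O(\bar r\|\psi_s\|_\infty^2),\qquad(x-z)\cdot n\ge\bar r/2.
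$$
Hence $E_s$ is $\delta$-round about $z$ with $\delta=C(\|P\psi_s\|_\infty+\|\psi_s\|_\infty^2)$. Now \eqref{eq:planes}, extended to $\partial E_s$ by continuity, gives $\|\psi_s\|_\infty\le C\delta$. This proves \eqref{eq:first}.

\step{Step 3: A contraction.} Let $\Gamma$ be the fundamental solution of $-\Delta$. For $r>0$ define
$$
T_r\psi(\omega)=r^d\int_\Sp\Gamma(\omega-r\omega')\psi(\omega')\d\omega'.
$$
On harmonics of degree $\ell$, this operator is multiplication by $r^{2-\ell}/(2\ell+d-2)$ if $r\ge1$, and by $r^{d+\ell}/(2\ell+d-2)$ if $r\le1$. Therefore, for $\psi=P\psi$,
$$
\|T_r\psi\|_2\le\frac{\min(1,r^{d+2})}{d+2}\|\psi\|_2.
$$
For such $\psi$ we also have, with some $C_*=C_*(d)$,
$$
\|T_r\psi\|_\infty\le\frac{\min(1,r^{d+2})}{d}\Big(\frac12\|\psi\|_\infty+C_*\|\psi\|_2\Big).
$$
Indeed, for $\frac12\le r\le2$ the kernel is bounded by the integrable function $C|\omega-\omega'|^{2-d}$, and we treat a small neighborhood of $\omega$ separately. For $r>2$ we subtract from the kernel its first-order Taylor polynomial in $\omega$, and for $r<\frac12$ the one in $r\omega'$. This does not change $T_r\psi$, and the remainder is bounded by $C\min(1,r^{d+2})$.

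Put $\eta=((d+2)C_*)^{-1}$ and $\|\psi\|_*=\|P\psi\|_2+\eta\|P\psi\|_\infty$. The two bounds give, for all $\psi$,
\begin{equation}\label{eq:contraction}
\|T_r\psi\|_*\le\gamma\,\frac{\min(1,r^{d+2})}{d}\,\|\psi\|_*,\qquad\gamma=\frac{d+1}{d+2}<1.
\end{equation}

\step{Step 4: Choice of a level.} For good levels put $e(s)=\|\psi_s\|_*$. By \eqref{eq:first}, $e(s)$ is comparable to $\|\psi_s\|_\infty$ as long as the latter is at most $c_1$. We will fix a small $\theta$, then a large $K$, and finally a small $\kappa_0$. In particular $e(0)<K\kappa$.

If $s$ is good and $\|\psi_s\|_\infty\le CK\kappa$, then by \eqref{eq:inward} the following levels remain good, with $\|\psi_{s'}\|_\infty\le c_1$, until the radius has been halved. On these levels $e$ and $r$ are continuous. Hence there are two possibilities. Either all levels are good, $e(s)<K\kappa$, and $r(s)\to0$ as $s\to\max u$, in which case the theorem is proved. Or there is a first level $s_*$ with $e(s_*)=K\kappa$. We assume the latter and derive a contradiction.

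By \eqref{eq:inward} there is $C_1\ge1$ such that, for small $\kappa_0$, all levels $s\ge s_*$ with $r(s)\ge\theta r(s_*)/C_1$ are good, with $\|\psi_s\|_\infty\le c_1$ and $e(s)\le C_1K\kappa\,r(s_*)/r(s)$. Let $\bar s$ maximize $e(s)r(s)^2$ among these levels, and put $\eps=e(\bar s)$. Comparison with $s_*$ gives
$$
r(\bar s)\ge r(s_*)/C_1,\qquad K\kappa\le\eps\le C_1^2K\kappa.
$$
After a dilation we have $r(\bar s)=1$. Then every level with $r(s)\ge\theta$ is good, and
\begin{equation}\label{eq:choice}
e(s)\min(1,r(s)^2)\le\eps,\qquad\|\psi_s\|_\infty\le\frac{C\eps}{\min(1,r(s))}.
\end{equation}
The second bound follows from \eqref{eq:first} for $s\le\bar s$, and from \eqref{eq:inward} for $s>\bar s$. Moreover, \eqref{eq:moments} holds with $\sigma=C\eps$ for all levels above $\bar s$. Finally, \eqref{eq:inward} applied from the level $0$ shows that $R:=r(0)\ge4$ if $K$ is large.

\step{Step 5: The contradiction.} Since $f$ is nonnegative and nondecreasing, the measure $\d\nu=f(0)\delta_0+f'(s)\d s$ on $[0,\max u)$ is nonnegative, and $f(u)=\int1_{E_s}\d\nu(s)$. Thus
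$$
u=H+\int N_s\d\nu(s),\qquad N_s=\Gamma*1_{E_s},
$$
with $H$ harmonic in $E_0$. Put
$$
a_s=\frac{\min(1,r(s)^d)}{d},\qquad a=\int a_s\d\nu(s)>0,\qquad b=\nabla H(0)+\int_{r(s)>4}\nabla N_s(0)\d\nu(s).
$$

We first estimate $H$. By \eqref{eq:moments} with $\sigma=C\kappa R$, on $\partial E_0$ the function $N_s$ differs from a constant by at most $C\kappa R^{2-d}r(s)^d$. For $r(s)\ge R/2$ this follows from the bound $C\kappa R^2$ for the potential of a shell of width $C\kappa R$. For $r(s)<R/2$ it follows from $|E_s|=|B^s|$ and the case $j=1$. Since $u=0$ on $\partial E_0$ and $R^{-d}r(s)^d\le da_s$, the oscillation of $H$ is at most $C\kappa aR^2$. Hence
\begin{equation}\label{eq:H}
|D^2H|\le C\kappa a\quad\text{in }B_2.
\end{equation}

From now on $x=\rho_{\bar s}(\omega)\omega\in\partial E_{\bar s}$, so that $|x|=1+O(\eps)$. We compare $N_s$ with $\Gamma*1_{B^s}$, whose gradient at $x$ is $-a_s(1+O(\eps))x$. If $r(s)>4$, the Hessian of the difference is $O(\eps)$ in $B_2$. If $\frac12\le r(s)\le4$, the gradient of the difference is at most $C|E_s\triangle B^s|^{1/d}\le C\eps^{1/d}$. If $r(s)<\frac12$, it is at most $Ca_s\eps$ at $x$, by \eqref{eq:moments}. Together with \eqref{eq:H}, this gives
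\begin{equation}\label{eq:grad}
\nabla u(x)=b-ax+O(a\eps^{1/d}).
\end{equation}

Next we estimate $\cR N_s(x)$. For good levels, polar coordinates give
\begin{equation}\label{eq:layer}
\cR N_s(x)=\int_\Sp\Gamma\big(x-\rho_s(\omega')\omega'\big)\,\rho_s(\omega')^d\,\psi_s(\omega')\d\omega'.
\end{equation}
Below, $\pi_s$ and $\pi$ denote polynomials of degree at most one in $\omega$. The symbol $o(\cdot)$ refers to $\eps\to0$ with $\theta$ fixed, uniformly in all other data.

\emph{Levels with $r(s)>4$.} The first-order Taylor polynomial of $\cR N_s$ at the origin is $x\wedge\nabla N_s(0)$. Subtracting it replaces $\Gamma(x-y)$ in \eqref{eq:layer} by its Taylor remainder $\Gamma_2(x,y)$. For $|x|\le2$ and $|y|\ge3$, the function $|y|^d\Gamma_2(x,y)$ is bounded, and so are its derivatives in $x$ and in $\log|y|$. By \eqref{eq:choice},
$$
\cR N_s(x)-x\wedge\nabla N_s(0)=T_{r(s)}\psi_s(\omega)+\pi_s(\omega)+O(\eps^2),
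$$
and the left-hand side is $O(\eps)$.

\emph{Levels with $\theta\le r(s)\le4$.} The kernels in \eqref{eq:layer} and in $T_{r(s)}$ are both bounded by $C_\theta|\omega-\omega'|^{2-d}$, and their difference is $o(1)$ away from the diagonal. Hence
$$
\cR N_s(x)=T_{r(s)}\psi_s(\omega)+o(a_s\eps),
$$
and the left-hand side is at most $C_\theta a_s\eps$.

\emph{Levels with $r(s)<\theta$.} Here $\cR N_s=\cR\,\Gamma*(1_{E_s}-1_{B^s})$, and we expand $\Gamma(x-y)$ in $y$. The zeroth-order term vanishes. The first-order term is a constant multiple of $|x|^{-d}x\wedge\int_{E_s}y\d y$. By \eqref{eq:moments},
$$
\cR N_s(x)=\pi_s(\omega)+O\big(a_s\eps(\theta+\eps)\big),
$$
and the left-hand side is $O(a_s\eps)$.

These bounds and \eqref{eq:H} show that $|\cR u(x)-x\wedge b|\le C_\theta a\eps$. On the other hand, $|\cR u(x)|\le C\eps(|b|+a)$ by \eqref{eq:psi} and \eqref{eq:grad}. Since $\omega$ is arbitrary, we obtain $|b|\le C_\theta a\eps$. Therefore
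$$
-x\cdot\nabla u=a(1+o(1)),\qquad x\wedge b=\omega\wedge b+o(a\eps).
$$
Inserting everything in \eqref{eq:psi}, we find that, uniformly on $\Sp$,
$$
a\,\psi_{\bar s}=\int_{r(s)\ge\theta}T_{r(s)}\psi_s\d\nu(s)+\pi+O(a\kappa+a\theta\eps)+o(a\eps).
$$
We have $\|\pi\|_*=0$, and $\|T_{r(s)}\psi_s\|_*\le\gamma a_s\eps$ by \eqref{eq:contraction} and \eqref{eq:choice}. Dividing by $a\eps$ gives
$$
1\le\gamma+\frac CK+C\theta+o(1),
$$
where $C$ depends only on $d$. This is false if $\theta$ is small, $K$ is large and then $\kappa_0$ is small. This finishes the proof of Theorem \ref{thm:3}. \qed

\section{General case}\label{sec:general}

From now on $d=10$. We call $u$ \emph{admissible} in an open set if it is a stable $C^2$ solution there for some $f\in\cF$. Such functions belong to $W^{3,p}_{\rm loc}$ for all $p<\infty$. The class is invariant under $u\mapsto a\,u(b\,\cdot+y)+c$ with $a,b>0$. We use the Morrey quantity
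$$
D(y,r)=r^{-8}\int_{B_r(y)}|\nabla u|^2,
$$
which is invariant under dilations.

By \cite[Theorem 1.2]{CFRS}, every stable $C^2$ solution in $B_1$ with locally Lipschitz $f\ge0$ satisfies $\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$, with $C$ depending only on the dimension. Thus, if $u$ is admissible in $B_{2r}(y)$, then
\begin{equation}\label{eq:CFRS}
D(y,r)^{1/2}\le C\inf_{c\in\R}\,r^{-10}\int_{B_{2r}(y)}|u-c|.
\end{equation}

\subsection{The deficit}

Let $u$ be admissible in $B_1$. We write $x=e^t\omega$ and regard $u$ as a function on the cylinder. The equation becomes
\begin{equation}\label{eq:cyl}
u_{tt}+8u_t+\Delta_\Sp u+e^{2t}f(u)=0.
\end{equation}
For $\xi=|x|^{-4}\phi(t,\omega)$, the ground state representation of \eqref{eq:Hardy} gives
\begin{equation}\label{eq:q}
Q[\xi]=q[\phi]:=\iint\Big(\phi_t^2+|\nabla_\Sp\phi|^2+\big(16-e^{2t}f'(u)\big)\phi^2\Big)\d\omega\d t\ge0.
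\end{equation}
We differentiate \eqref{eq:cyl} in $t$ and use \eqref{eq:cyl} again to eliminate $f(u)$. This gives the key identity
\begin{equation}\label{eq:key}
\big(-\partial_t^2-\Delta_\Sp+16-e^{2t}f'(u)\big)u_t=2\,(3u_{tt}-\Delta_\Sp u).
\end{equation}
Put
$$
\cA(t)=\int_\Sp u_t^2,\qquad\cE(t)=\int_\Sp\big(3u_t^2+|\nabla_\Sp u|^2\big).
$$
Let $\zeta=\zeta(t)$ be Lipschitz with compact support in $(-\infty,0)$. Multiplying \eqref{eq:key} by $\zeta^2u_t$ and integrating by parts, we obtain the formula for the deficit
\begin{equation}\label{eq:deficit}
0\le q[\zeta u_t]=\int\big(\cA\,\zeta'^2-\cE\,(\zeta^2)'\big)\d t.
\end{equation}
If $\phi$ is a test function supported where $\zeta=1$, then \eqref{eq:key}, the Cauchy--Schwarz inequality for $q$, and $f'\ge0$ give
\begin{equation}\label{eq:wave-approx}
\Big|\iint\phi\,(3u_{tt}-\Delta_\Sp u)\Big|\le C\,q[\zeta u_t]^{1/2}\,\|\phi\|_{H^1(\R\times\Sp)}.
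\end{equation}

We need three lemmas. The first is essentially the BMO estimate of \cite{PZZ}.

\begin{lemma}\label{lem:mono}
There is $C_0\ge1$ such that $D(y,r)\le C_0D(y,r')$ whenever $r\le r'$ and $u$ is admissible in $B_{r'}(y)$.
\end{lemma}

\begin{proof}
We may assume $y=0$, $r'=1$ and $r=e^{\tau}$ with $\tau\le-1$. Let $\zeta=\min(1,e^{t-\tau})$ for $t\le-1$, and let $\zeta$ decrease linearly to zero on $[-1,-\frac12]$. This choice is allowed in \eqref{eq:deficit}, because $\cE(t)=O(e^{2t})$ as $t\to-\infty$. Since $\cA\le\cE$, we get
$$
D(0,e^\tau)\le\int_{-\infty}^\tau\cE\,e^{2(t-\tau)}\d t\le C\int_{-1}^0\cE\d t\le CD(0,1).\qedhere
$$
\end{proof}

The second lemma is an elementary $\eps$-regularity statement; see \cite{FF} for a criterion which is uniform in $f$.

\begin{lemma}\label{lem:eps}
There is $\eps_0>0$ with the following property. Let $u$ be admissible in $B_r(y)$, with mean value at most $M$ on this ball. If $D(y,r)\le\eps_0^2$ and $r^2f(M+2)\le\eps_0$, then $u\le M+1$ in $B_{r/2}(y)$.
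\end{lemma}

\begin{proof}
Let $y=0$ and $r=1$, and fix $x\in B_{1/2}$. For $\theta\le\frac18$ put $r_j=\theta^j/2$ and $a_j=D(x,r_j)^{1/2}$, and let $m_j$ be the mean of $u$ on $B_{r_j}(x)$. By Poincar\'e's inequality,
$$
a_0\le C\eps_0,\qquad m_0\le M+C\eps_0,\qquad|m_{j+1}-m_j|\le C_\theta a_j.
$$

Suppose that $m_j\le M+1$, and rescale $B_{r_j}(x)$ to $B_1$. We test the equation with $\chi\min\{(u-M-1)_+,1\}$, where $\chi$ is a cutoff equal to one on $B_{1/2}$. Since $(u-M-1)_+\le|u-m_j|$, the integral of $-\Delta u$ over $B_{1/2}\cap\{u\ge M+2\}$ is at most $Ca_j^2$. On the rest of $B_{1/2}$ we have $-\Delta u\le\eps_0\theta^{2j}$. Hence
$$
\|\Delta u\|_{L^1(B_{1/2})}\le Cb_j,\qquad b_j:=a_j^2+\eps_0\theta^{2j}.
$$
So in $B_{1/2}$ the function $u$ is the sum of a Newtonian potential with $L^1$ norm at most $Cb_j$ and a harmonic function whose gradient is at most $C(a_j+b_j)$ in $B_{1/4}$. By \eqref{eq:CFRS},
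$$
a_{j+1}\le C\theta a_j+C_\theta b_j.
$$

Fix $\theta$ with $C\theta\le\frac14$, then $K$ large, then $\eps_0$ small. By induction, $a_j\le K\eps_02^{-j}$ and $m_j\le M+1$ for all $j$. Thus $u(x)=\lim m_j\le M+1$.
\end{proof}

The third lemma is known from \cite[Section 4]{CFRS}. We include the short proof.

\begin{lemma}\label{lem:approx}
Let $u$ be a stable weak solution in $\Omega$ with $f\in\cF$, and let $B$ be a ball with $\overline B\subset\Omega$. There are admissible functions $u_k\le u$ in $B$, with nonlinearities $f_k\le f$, such that $u_k\to u$ in $H^1(B)$.
\end{lemma}

\begin{proof}
Let $f_k$ equal $f$ on $(-\infty,k]$ and its tangent line on $[k,\infty)$. Let $H\le u$ be harmonic in $B$ with $u-H\in H^1_0(B)$. Since $u$ is a supersolution, monotone iteration from $H$ gives the minimal solution $u_k\in H+H^1_0(B)$ of $-\Delta u_k=f_k(u_k)$, and $H\le u_k\le u_{k+1}\le u$. As $f_k$ is globally Lipschitz, $u_k\in C^2(B)$. It is stable because $f_k'(u_k)\le f'(u)$.

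Let $w_k=u-u_k$, which decreases to some $w\ge0$. We have $\int_Bf(u)(u-H)=\int_B|\nabla(u-H)|^2<\infty$. By dominated convergence and convexity,
$$
\int_B|\nabla w_k|^2=\int_B\big(f(u)-f_k(u_k)\big)w_k\to\int_B\big(f(u)-f(u-w)\big)w\le\int_Bf'(u)w^2.
$$
Thus $w\in H^1_0(B)$, extended by zero, satisfies $Q[w]\le0$. So it minimizes $Q$ on a larger ball, and there $-\Delta w=f'(u)w\ge0$. Since $w$ vanishes outside $B$, the strong maximum principle gives $w=0$. The last display now shows that $w_k\to0$ in $H^1(B)$.
\end{proof}

\subsection{Decay or symmetry}

The following alternative is the heart of the proof.

\begin{proposition}\label{prop:alt}
For every $\kappa>0$ there is $L>0$ such that, for every nonconstant admissible function $u$ in $B_1$, at least one of the following holds.
\begin{enumerate}
\item[(i)] $D(0,e^{-L})\le\frac13D(0,1)$.
\item[(ii)] There is a domain $E$ with $B_{e^{-L}}\subset E$ and $\overline E\subset B_1$, which is $\kappa$-round about the origin, and a number $s$ such that $u=s$ on $\partial E$ and $u>s$ in $E$.
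\end{enumerate}
\end{proposition}

\begin{proof}
Suppose not. Then for some $\kappa$ and every $k\in\mathbb N$ there is a function for which both statements fail with $L=4k^2$. We normalize it by $D(0,1)=1$. By Lemma \ref{lem:mono},
\begin{equation}\label{eq:two-sided}
(3C_0)^{-1}\le D(0,r)\le C_0\quad\text{for }e^{-L}\le r\le1.
\end{equation}
In particular, the integral of $\cE$ over any unit interval in $[-L,0]$ is bounded by a universal constant.

\step{Step 1: A scale with small deficit.} Let $\zeta$ be the even function which equals $1$ on $[0,\frac12]$, equals $\cos(\frac\pi2(t-\frac12))$ on $[\frac12,\frac32]$, and vanishes on $[\frac32,\infty)$. Then $\sum_{j\in\mathbb Z}\zeta(t+2j)^2=1$. We apply \eqref{eq:deficit} with $\zeta_j(t)=\zeta(t/k+2j)$, $j=1,\dots,k$, and sum over $j$.

We have $\sum\zeta_j'^2\le Ck^{-2}$ on $[-L,0]$. The derivative of $\sum\zeta_j^2$ is $O(k^{-1})$ and is supported in two intervals of length $k$. Hence $\sum_jq[\zeta_ju_t]\le C$, and $q[\zeta_ju_t]\le C/k$ for some $j$.

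We dilate so that $t=-2jk$ is moved to $t=0$, and subtract the mean value on $B_1$. Call the resulting function $u_k$ and its nonlinearity $f_k$. It satisfies the bounds \eqref{eq:two-sided} for $|\log r|\le k/2$. Along a subsequence, $u_k\to v$ weakly in $H^1_{\rm loc}(\R^{10})$ and strongly in $L^2_{\rm loc}$. The limit is superharmonic and satisfies $D(0,r)\le C_0$ for all $r$. It is not constant, by \eqref{eq:CFRS} and \eqref{eq:two-sided}. By \eqref{eq:wave-approx},
\begin{equation}\label{eq:wave}
3v_{tt}=\Delta_\Sp v\quad\text{in the sense of distributions on }\R\times\Sp.
\end{equation}

\step{Step 2: The limit is logarithmic up to a bounded function.} By \eqref{eq:wave}, the spherical mean of $v$ is of the form $\beta-\alpha t$, and the nonnegative measure $\mu=-(v_{tt}+8v_t+\Delta_\Sp v)$ equals $-4v_{tt}-8v_t$. Its spherical mean is $8\alpha$. If $\alpha=0$, then $\mu=0$, so $v$ is harmonic, and the bound $D\le C_0$ forces it to be constant. Hence $\alpha>0$.

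The function $W=v-\beta+\alpha t$ also solves \eqref{eq:wave}. By Poincar\'e's inequality on $\Sp$, its $L^2$ norm on $[\tau,\tau+1]\times\Sp$ is bounded uniformly in $\tau$. For $\chi\in C_c^\infty(\R)$ put $W_\chi(\omega)=\int W(t,\omega)\chi(t)\d t$. Then $\Delta_\Sp^mW_\chi=3^mW_{\chi^{(2m)}}$ for all $m$. By Sobolev's embedding, $W_\chi$ is bounded on $\Sp$, uniformly over all translates of $\chi$.

Integrating $\mu$ against $\chi(t)$ gives the bounded density $8\alpha\int\chi-4W_{\chi''}+8W_{\chi'}$ on $\Sp$. Consequently $\mu([\tau,\tau+1]\times F)\le C|F|$ for all $\tau\in\R$ and all Borel sets $F\subset\Sp$.

Consider the functions $v(e^\tau x)+\alpha\tau$ on the annulus $\{\frac14<|x|<4\}$. They are uniformly bounded in $L^2$, and minus their Laplacians are nonnegative measures giving mass at most $C\varrho^9$ to balls of radius $\varrho$. The Newtonian potential of such a measure in $\R^{10}$ is bounded and H\"older continuous. Therefore $W$ is bounded and continuous on $\R\times\Sp$. In particular, $v\to+\infty$ at the origin.

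\step{Step 3: The limit equation.} We have $\int_{B_1}f_k(u_k)\le C\int_{B_2}|\nabla u_k|\le C$. For every $M$, the set $B_1\cap\{v>M+1\}$ has positive measure. Since $f_k$ is nondecreasing, it follows that $\sup_kf_k(M)<\infty$. By convexity $0\le f_k'(M)\le f_k(M+1)$. So along a subsequence $f_k\to g$ locally uniformly, where $g$ is nonnegative, nondecreasing and convex.

Let $z\neq0$ and $M=v(z)+1$. By the continuity of $v$ and \eqref{eq:CFRS}, the assumptions of Lemma \ref{lem:eps} hold for $u_k$ in $B_r(z)$, if $r$ is small and $k$ is large. Thus $f_k(u_k)$ is uniformly bounded near $z$. By elliptic regularity,
\begin{equation}\label{eq:C1}
u_k\to v\quad\text{in }C^1_{\rm loc}(\R^{10}\setminus\{0\}).
\end{equation}
Away from the origin, $-\Delta v=g(v)$ and $v\in W^{3,p}_{\rm loc}$ for all $p<\infty$.

We write $X\asymp Y$ if $X/Y$ lies between two positive constants. The spherical mean of $e^{2t}g(v)$ is $8\alpha$, the function $v+\alpha t$ is bounded, and $g$ is monotone. Hence $g(s)\asymp e^{2s/\alpha}$ on $\R$. Using also $g'(s)\le g(s+1)$, we obtain
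$$
G:=\tfrac14e^{2t}g(v)\asymp1,\qquad0\le V:=\tfrac14e^{2t}g'(v)\le C.
$$
By elliptic estimates, $v_t$ and $\nabla_\Sp v$ are bounded on the cylinder.

\step{Step 4: The limit is radial.} Combining $-\Delta v=g(v)$ with \eqref{eq:wave}, we find that on each ray $v$ solves the ordinary differential equation
\begin{equation}\label{eq:ode}
v''+2v'+\tfrac14e^{2t}g(v)=0,
\end{equation}
where primes denote derivatives in $t$. The bounded function $w=-v'$ satisfies $w'+2w=G$. Hence $w(t)=\int_{-\infty}^te^{-2(t-s)}G\d s\asymp1$, and $w'$ is bounded. In particular $v$ is strictly monotone on rays, so the chain rule applies to $g(v)$ almost everywhere. From $G'=2G-Vw$ we get
\begin{equation}\label{eq:w}
w''=(4-V)w.
\end{equation}
Put $m=G/w=2+w'/w$. Then $m\asymp1$.

Let $\varphi$ be a component of $x\wedge\nabla v$. It is bounded, and by \eqref{eq:ode}, on almost every ray,
$$
\varphi''+2\varphi'+V\varphi=0.
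$$
Since $V\varphi$ and $\varphi$ are bounded, so is $\varphi'$. We fix such a ray and show that $S:=\sup|\varphi|$ vanishes on it.

The potential $V$ can be eliminated by means of \eqref{eq:w}. Indeed, the bounded function $Y=\frac12(\varphi'-\varphi w'/w)$ satisfies $Y'=-m(Y+\varphi)$. Therefore
$$
Y(t)=-\int_{-\infty}^tm(s)\,e^{-\int_s^tm}\,\varphi(s)\d s.
$$
This is an average of $-\varphi$ with respect to a probability density which is bounded from below on $[t-1,t]$. It follows that $|Y|\le S$ and $|\varphi'|\le CS$.

Let $t_1$ be a zero of $\varphi$. Then $|\varphi|\le S/2$ on an interval $[t_1-c,t_1]$ of fixed length. Hence
$$
\tfrac12|\varphi'(t_1)|=|Y(t_1)|\le(1-c')S,
$$
with $c'>0$ independent of $t_1$. Suppose that $\varphi>0$ on $(t_1,t_2)$, where $t_2\le\infty$. There $(\varphi'+2\varphi)'=-V\varphi\le0$, so $\varphi'+2\varphi\le\varphi'(t_1)$, and thus $\varphi\le\frac12\varphi'(t_1)\le(1-c')S$. The same applies to $-\varphi$. If $\varphi$ has zeros tending to $-\infty$, we conclude that $S\le(1-c')S$, that is, $S=0$.

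Otherwise we may assume that $\varphi>0$ on a half-line $(-\infty,t_1)$. There $\varphi'+2\varphi$ is bounded and nonincreasing. Let $2\ell$ be its limit at $-\infty$. The formula $\varphi(t)=\int_{-\infty}^te^{-2(t-s)}(\varphi'+2\varphi)\d s$ shows that $0<\varphi\le\ell$ and that $\varphi\to\ell$ at $-\infty$. Since $V\varphi$ is integrable at $-\infty$, so is $V$. But by \eqref{eq:w} we have $Vw=4w-w''$, with $w\asymp1$ and $w'$ bounded. So $V$ is not integrable at $-\infty$, and this case cannot occur.

We have shown that $v$ is radial, that is, $v=\beta-\alpha\log|x|$. By \eqref{eq:C1}, for large $k$ the level set $\{u_k=\beta\}$ contains a radial graph close to $\Sp$ which bounds a $\kappa$-round domain. Inside this domain $u_k>\beta$, by the strong minimum principle. Undoing the dilation, we see that (ii) holds, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

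Fix a point of $\Omega$, which we take to be the origin. Let $u_k$ be given by Lemma \ref{lem:approx} in a ball around it. Let $\kappa\le\kappa_0$, let $L$ be given by Proposition \ref{prop:alt}, and put $r_j=e^{-jL}$. We compute $D$ for the function $u$ and distinguish two cases.

\step{Case 1:} $D(0,r_{j+1})\le\frac12D(0,r_j)$ for all large $j$. Then $D(0,r_j)$ decays geometrically. By Poincar\'e's inequality, the mean values of $u$ on $B_{r_j}$ are bounded by some number $M-1$. If we fix $j$ large, then for all large $k$ the assumptions of Lemma \ref{lem:eps} hold for $u_k$ in $B_{r_j}$, because $f_k\le f$. Hence $u\le M+1$ in $B_{r_j/2}$. Being superharmonic, $u$ is also locally bounded from below. Thus $0\notin\Sigma(u)$.

\step{Case 2:} $D(0,r_{j+1})>\frac12D(0,r_j)$ for some arbitrarily large $j$. Fix such a $j$ and put $U=B_{r_{j+1}}$. For large $k$, alternative (i) of Proposition \ref{prop:alt} fails for $u_k$ in $B_{r_j}$. So there is a $\kappa$-round domain containing $U$ on whose boundary $u_k$ is constant. We apply Theorem \ref{thm:3} to $u_k$ minus this constant, and call the critical point $x_k$. Averaging \eqref{eq:mono} over $x'$ gives
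$$
u_k(x)\le C|x-x_k|^{-10}\|u_k\|_{L^1(B_{r_j})},\quad\forall x\in U\setminus\{x_k\}.
$$
Along a subsequence $x_k\to x_\infty$, and $u$ is locally bounded in $U\setminus\{x_\infty\}$. Thus $U$ contains at most one singular point.

\medskip
In both cases the origin is not an accumulation point of $\Sigma(u)$.

Now assume that $0\in\Sigma(u)$. Then Case 2 occurs for every $\kappa$, with $x_\infty=0$. Since $u_k\le u$, elliptic estimates give $u_k\to u$ in $C^1_{\rm loc}(U\setminus\{0\})$. Hence \eqref{eq:angle} and \eqref{eq:mono} hold for $u$ in $U\setminus\{0\}$, with $x_0=0$. As $\kappa$ is arbitrary, \eqref{eq:angle} gives the second bound in \eqref{eq:asym}. As $u$ is unbounded near the origin, \eqref{eq:mono} shows that $u(x)\to+\infty$ as $x\to0$.

Finally, $D(0,r)\le C$ for small $r$, by Lemmas \ref{lem:mono} and \ref{lem:approx}. Using \eqref{eq:mono} and the monotonicity of $f$, and testing the equation with a cutoff, we obtain
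$$
f(u(x))\le C|x|^{-10}\int_{B_{|x|/2}}f(u)\le C|x|^{-11}\int_{B_{|x|}}|\nabla u|\le C|x|^{-2}.
$$
So in $B_{|x|/2}(x)$, both $|\Delta u|$ and the mean value of $|\nabla u|^2$ are $O(|x|^{-2})$. The interior gradient estimate gives $|\nabla u(x)|\le C/|x|$. This finishes the proof of Theorem \ref{thm:1}. \qed

\subsection{Proof of Theorem \ref{thm:2}}

We may assume that $u$ is not constant. Since $u$ is superharmonic, its mean value on $B_R$ is at most $u(0)$. By the growth assumption, the mean value of $|u|$ on $B_R$ is therefore $O(R^\eps)$ for every $\eps>0$. By \eqref{eq:CFRS}, $D(0,R)=O(R^{2\eps})$ as $R\to\infty$.

Let $\kappa\le\kappa_0$, let $L$ be given by Proposition \ref{prop:alt}, and put $R_j=e^{jL}$. If $D(0,R_j)\le\frac13D(0,R_{j+1})$ for all large $j$, then $D(0,R_j)\ge c\,3^j$ for large $j$, with $c>0$. This contradicts the bound above when $\eps$ is small. Hence alternative (ii) holds in infinitely many of the balls $B_{R_{j+1}}$, and the corresponding $\kappa$-round domains exhaust $\R^{10}$.

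By Theorem \ref{thm:3}, $u$ has exactly one critical point $x_0$ in $\R^{10}$, and \eqref{eq:angle} holds everywhere. Letting $\kappa\to0$, we get $(x-x_0)\wedge\nabla u=0$. Thus $u$ is radially symmetric about $x_0$. \qed

\end{document}
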